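\documentclass[10pt]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\sX}{{\mathfrak X}}
\newcommand{\sY}{{\mathfrak Y}}
\newcommand{\sS}{{\mathfrak S}}
\newcommand{\sD}{{\mathfrak D}}
\newcommand{\sT}{{\mathfrak T}}
\newcommand{\sB}{{\mathfrak B}}
\newcommand{\sU}{{\mathfrak U}}
\newcommand{\sQ}{{\mathfrak Q}}
\newcommand{\bun}{{\mathfrak Bun}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ind}{{\rm Ind}}
\newcommand{\rk}{\operatorname{rk}}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
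\newtheorem{prop}[subsection]{Proposition}
\newtheorem{defn}[subsection]{Definition}

\begin{document}

\title[The Hodge conjecture for moduli of $G$-bundles]
{The Hodge conjecture for moduli of $G$-bundles and for Galois covers of the general curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every connected reductive group $G$, the moduli space of semistable
$G$-bundles on a complex curve has a desingularization whose Chow motive is
built from the curve and the Prym varieties of its \'etale covers. We prove
this, and we show that the Weil classes on these Prym varieties are algebraic,
whatever the Galois group. The standard conjectures follow for the
desingularization. So does the Hodge conjecture, when the curve is very general
of genus at least $2\rk G+2$.
\end{abstract}

\maketitle

Let $C$ be a smooth complex projective curve of genus $g\ge 2$, let $G$ be a
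connected reductive group, and let $M$ be a component of the moduli space of
semistable $G$-bundles on $C$. Arapura and Dhillon \cite{AD} showed that the
Andr\'e motive of the stack of $G$-bundles is generated by $h^1(C)$, and they
deduced the same for the stable locus of $M$ in low degrees. The main use for a
statement of this kind is to carry the conjectures on algebraic cycles from the
curve to the moduli space. For that one needs a smooth projective model, all
degrees, and correspondences that are algebraic and not just motivated. These
are available for the smooth moduli spaces of vector bundles and parabolic vector
bundles, where the Hodge conjecture over a very general curve has long been
known \cite{BKN, BN, dB, Ar}. For other groups and degrees $M$ is nearly always
singular. Our purpose is to treat all of them.

We show that $M$ has a desingularization $\widetilde M$ whose Chow motive is a
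summand of a sum of twisted motives of products $C^k\times P$, where $P$ is a
Prym variety of an \'etale Galois cover of $C$ (theorem \ref{thm:motive}). Hence
$\widetilde M$ satisfies the standard conjectures for every curve. The Prym
varieties cannot be left out, and they bring exceptional Hodge classes with them
(proposition \ref{prop:example}). These are Weil classes. They were known to be
algebraic for cyclic covers \cite{Sc}, and more generally for abelian ones
\cite{PZ}. We prove that they are algebraic for every finite Galois group and
every curve (theorem \ref{thm:det}).

Together with the monodromy theorem of Landesman, Litt and Sawin \cite{LLS},
this gives the Hodge conjecture in two settings, with $C$ very general. It holds
for all powers of any \'etale Galois cover of $C$ whose group has irreducible
representations of dimension at most $g/2-1$ (theorem \ref{thm:covers}). It also
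holds for all powers of $\widetilde M$ when $g\ge 2\rk G+2$, and when $g\ge 4$
if $G$ is one of $GL_n$, $SL_n$, $PGL_n$, $Sp_{2n}$, $SO_n$, $Spin_n$
(theorem \ref{thm:main}). We do not prove the Hodge conjecture for special
curves. The conjecture at the end of \cite{AD}, which concerns only the stable
locus, is not addressed either.

\section{Stacks}

Everything is defined over $\C$. Reductive groups other than $G$ may be
disconnected. A {\em quotient stack} is a stack $[R/K]$, with $R$ a separated
algebraic space of finite type and $K$ a linear algebraic group. One can always
take $K=GL_n$. We write $\bun_H$ for the stack of $H$-bundles on $C$. Its open
substacks of finite type are quotient stacks. A {\em stratification} is a finite
ordered partition into locally closed pieces, each of which is open in its union
with the later ones.

For a reductive group $H$, let $\sX^H=\Hom(BH,\sX)$ be the stack of pairs
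consisting of an object $x$ of $\sX$ and a homomorphism $H\to Aut(x)$.
Homomorphisms out of $H$ are rigid up to conjugation \cite{Br2}, so
\begin{equation}\label{eq:fixed}
[R/K]^H=\coprod_\phi\, [R^{\phi(H)}/Z_K(\phi(H))],
\end{equation}
where $\phi$ runs over the conjugacy classes of homomorphisms $H\to K$, and
$Z_K$ denotes the centralizer. Since $\bun_G=\Hom(C,BG)$ and $C$ is connected,
we get
\begin{equation}\label{eq:bunfixed}
\bun_G^H=\Hom(C,(BG)^H)=\coprod_{\phi:H\to G}\bun_{Z_G(\phi(H))}.
\end{equation}

Suppose now that $\sX=[R/K]$ is smooth, that $K=GL_n$, and that there is a good
quotient $R\to X$. Let $\Gamma\subset K$ be a reductive subgroup with normalizer
$N$. Let $R_\Gamma$ be the set of points that have closed orbit and stabilizer
$\Gamma$. Luna's slice theorem \cite{Lu} shows that $R_\Gamma$ is open in
$R^\Gamma$, that $\sS_\Gamma=[R_\Gamma/N]$ is a locally closed substack of $\sX$,
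and that the varieties $R_\Gamma/(N/\Gamma)$ stratify $X$.

By a {\em pair} $(\sX,D)$ we mean a smooth quotient stack with finitely many
smooth divisors $D_i$ that meet transversally. Let $D_I^\circ$ be the locus of
points that lie on $D_i$ exactly for $i\in I$. The set $I$ may be empty. When
there is a good quotient, the {\em strata} of the pair are the connected
components of the intersections $\sS_\Gamma\cap D_I^\circ$. After a blow up the
divisors are the strict transforms and the exceptional divisor. After a root
construction along $D_i$, that divisor is replaced by its root.

\begin{thm}[Kirwan, Edidin--Rydh, Bergh, Bergh--Rydh]\label{thm:res}
Let $\sX=[R/GL_n]$ be smooth and connected, with a projective good quotient $X$.
Assume that the general fibre of $R\to X$ is one orbit. Then there is a sequence
of pairs with projective good quotients, starting at $(\sX,\emptyset)$, in which
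each pair is obtained from the previous one in one of two ways:
\begin{enumerate}
\item as an open substack of a blow up, whose centre is smooth, has normal
crossings with the divisors, and is a union of strata;
\item as a root stack along one of the divisors.
\end{enumerate}
In the last pair all orbits are closed, and the good quotient $\widetilde X$ is
smooth. The map $\widetilde X\to X$ is an isomorphism over the open stratum.
\end{thm}

\begin{proof}
We indicate where the description of the centres comes from. Kirwan's procedure
\cite{Kir}, in the form \cite[2.11]{ER}, blows up the locus where the stabilizer
has the largest dimension and then removes the unstable points. This locus is a
union of strata. The procedure ends with a gerbe over a smooth Deligne--Mumford
stack. To the latter we apply destackification \cite[theorem B]{BR}, and we pull
the operations back to the gerbe. The coarse spaces stay projective
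\cite[\S1]{BR}.

Destackification first blows up maximal loci of the divisorial index, and then
runs the algorithm of \cite{Be}. Apart from root constructions along the
divisors, each step blows up either an intersection of divisors or the maximal
locus of a pointwise invariant. These invariants, called conormal invariants in
\cite{Be}, depend only on the stabilizer, its representation on the tangent
space, and the divisors through the point with their normal characters. Such
data are constant along a stratum. By functoriality, nothing is changed over the
open stratum.
\end{proof}

\section{Chow Groups and Motives}

A smooth projective variety whose Chow groups come from those of other varieties
has a motive that comes from them too. This principle goes back to Bloch and
Srinivas \cite{BS}; see also \cite{Vi}. We put it in a form that can be checked
piece by piece on a stack, in the manner of \cite{CL}.

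Let $A_*$ denote Chow groups with rational coefficients, defined for quotient
stacks as in \cite{EG}. Fix a collection $\cP$ of smooth projective varieties.
For $P\in\cP$, a class $\gamma\in A_*(P\times\sX)$ gives a map
$$\gamma_*:A_*(P)\to A_*(\sX),\qquad \gamma_*(a)=p_{2*}(p_1^*a\cap\gamma).$$

\begin{defn}
A quotient stack $\sX$ is {\em spanned} (by $\cP$) if $A_*(\sX)$ is the sum of
the images of countably many such maps. A stack locally of finite type is
spanned if all its open substacks of finite type are. We call $\sX$
{\em admissible} if $\sX^H$ is spanned for every reductive group $H$.
\end{defn}

\begin{prop}\label{prop:BS}
If a smooth projective variety $X$ is spanned, then its Chow motive is a direct
summand of a finite sum $\bigoplus h(P_j)(m_j)$ with $P_j\in\cP$.
\end{prop}

\begin{proof}
Choose a countable algebraically closed field $k\subset\C$ over which $X$ and
the spanning correspondences $\gamma_j\in A_*(P_j\times X)$ are defined. We
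claim that, for every closed $k$-subvariety $V\subset X$, each class in
$A_*(V\times X)$ is a finite sum $\sum\gamma_j\circ a_j$ with
$a_j\in A_*(V\times P_j)$. We may assume that $V$ is irreducible. Embed $k(V)$
in $\C$ over $k$. The generic fibre of our class can be written over $\C$ as
$\sum\gamma_{j*}a_j$. By specializing to a finite extension of $k(V)$ and taking
a norm, we can choose the $a_j$ over $k(V)$. After extending them over $V$, we
are left with a class supported over a smaller subvariety. The claim follows by
induction. Now take $V=X$ and the class of the diagonal.
\end{proof}

\begin{lemma}\label{lemma:span}
The following hold for quotient stacks.
\begin{enumerate}
\item An open substack of a spanned stack is spanned. A stack with a
stratification by spanned stacks is spanned.
\item The image of a spanned stack under a proper representable map is spanned.
\item A torsor under a vector bundle is spanned if and only if its base is.
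\item If $\sX$ is spanned, then so are $\sX\times B\Gm$, the projectivization of
a vector bundle on $\sX$, and the gerbe of $n$th roots of a line bundle on $\sX$.
\end{enumerate}
Statements (1) and (4) remain true with ``admissible'' in place of ``spanned''.
\end{lemma}

\begin{proof}
Flat pullback, proper pushforward and Chern classes commute with the action of
correspondences. Thus (1) follows from the localization sequences for $\sX$ and
$P\times\sX$. A proper surjection is onto on rational Chow groups, which gives
(2). Homotopy invariance gives (3). We have $A_*(\sX\times B\Gm)=A_*(\sX)[t]$.
The other two stacks in (4) are open in vector bundles over $\sX\times B\Gm$.

For the last assertion, note that $\sX\mapsto\sX^H$ preserves open immersions,
closed immersions and vector bundles, and that $(B\Gm)^H$ is a disjoint union of
copies of $B\Gm$.
\end{proof}

\begin{lemma}\label{lemma:tori}
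Let a reductive group $Q$, with maximal torus $T$, act on a variety $R$.
\begin{enumerate}
\item If $[R/T]$ is spanned, so is $[R/Q]$. The converse holds when $Q$ is a
product of general linear groups.
\item Let $T_1\to T$ be a homomorphism of tori. If $[R/T]$ is spanned, so is
$[R/T_1]$. The converse holds when the homomorphism is onto.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B\supset T$ be a Borel subgroup of $Q^0$. The map $[R/T]\to[R/B]$ is a
tower of torsors under vector bundles. The map $[R/B]\to[R/Q]$ is proper and
surjective, and it is a tower of projective bundles if $Q$ is a product of
general linear groups. This proves (1).

With rational coefficients one has
$$A_*([R/T_1])=A_*([R/T])\otimes_{A^*(BT)}A^*(BT_1),$$
by the presentation in \cite[\S2]{Br1}. The same holds for $P\times R$, and the
first half of (2) follows. If $T_1\to T$ is onto, then $A^*(BT_1)$ is a polynomial
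ring over $A^*(BT)$. Setting the new variables to zero gives the second half.
\end{proof}

\begin{lemma}\label{lemma:strata}
Let $\sX$ be a smooth quotient stack with a good quotient $X$. Let $\sD\subset\sX$
be an admissible locally closed substack, and let $\sS$ be a connected component
of $\sS_\Gamma\cap\sD$. Then $\sS$ is admissible, and its image in $X$ is spanned.
\end{lemma}

\begin{proof}
Write $\sX=[R/K]$ with $K=GL_n$, and $\sS=[R'/N]$ with $R'\subset R_\Gamma$. Put
$Z=Z_K(\Gamma)$. By \eqref{eq:fixed}, $[R'/Z]$ is open in $\sD^\Gamma$, so it is
spanned. Since $Z$ is a product of general linear groups, $[R'/T]$ is spanned for
a maximal torus $T\subset Z$.

As $\Gamma$ is reductive, $N^0=\Gamma^0Z$. Therefore $T$ maps onto a maximal torus
$\overline T$ of $N/\Gamma$, and $[R'/\overline T]$ is spanned. Any torus mapping
to $N/\Gamma$ lands in a conjugate of $\overline T$. By lemma \ref{lemma:tori},
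$[R'/Q]$ is spanned for every reductive group $Q$ that acts through a
homomorphism to $N/\Gamma$.

The choice $Q=N/\Gamma$ gives the image of $\sS$ in $X$. For $\phi:H\to N$, the
fixed locus $(R')^{\phi(H)}$ is $R'$ if $\phi(H)\subset\Gamma$, and it is empty
otherwise. So the choices $Q=Z_N(\phi(H))$ account for all of $\sS^H$.
\end{proof}

\begin{thm}\label{thm:general}
In the situation of theorem \ref{thm:res}, if $\sX$ is admissible then
$\widetilde X$ is spanned.
\end{thm}

\begin{proof}
We show by induction that all the $D_I^\circ$ are admissible, for every pair in
the sequence. This property passes to open substacks. A root construction either
leaves $D_I^\circ$ unchanged or replaces it by the gerbe of roots of a line
bundle, so lemma \ref{lemma:span} applies.

Consider a blow up with centre $\sY$ and normal bundle $\mathcal N$. Each
$\sY\cap D_I^\circ$ is stratified by strata of the pair, so it is admissible by
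lemma \ref{lemma:strata}. Over a connected component of it, the strict transform
of $D_i$ meets $\PP(\mathcal N)$ in nothing, in a hyperplane subbundle, or in
everything. These hyperplanes are transverse. Thus each new $D_J^\circ$ is either
open in an old one, or is stratified by open substacks of projective bundles over
admissible stacks. This completes the induction.

In the last pair all orbits are closed, so the images of the strata stratify
$\widetilde X$. They are spanned, by lemma \ref{lemma:strata}.
\end{proof}

\section{Motive of the Moduli Space}

Let $\Lambda$ be a local system of $\Q$-vector spaces on $C$ with finite
monodromy. Its {\em Prym variety} $P(\Lambda)$ is the abelian variety, defined up
to isogeny, with $H^1(P(\Lambda),\Q)=H^1(C,\Lambda)$. For example, $P(\Q)$ is the
Jacobian. If $\Lambda$ comes from the regular representation of a quotient of
$\pi_1(C)$, then $P(\Lambda)$ is the Jacobian of the corresponding cover.

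Let $Z$ be a reductive group. Choose a maximal torus and a Borel subgroup
$T\subset B\subset Z^0$. Let $B'$ be the normalizer of $B$ in $Z$, and let $T'$ be
the normalizer of $T$ in $B'$. Then
$$B'=U\rtimes T',\qquad T'/T=\pi_0(Z),\qquad Z/B'=Z^0/B,$$
where $U$ is the unipotent radical of $B$. The group $\pi_0(Z)$ acts on the
character space $X^*(T)\otimes\Q$. Each homomorphism $\pi_1(C)\to\pi_0(Z)$
therefore defines a local system, which we say is {\em of type $Z$}.

The proof of the next proposition uses a version of Drinfeld's compactification
of the space of Borel reductions \cite{BG}.

\begin{prop}\label{prop:bun}
The stack $\bun_Z$ is spanned by the varieties $C^k\times P(\Lambda)$, with
$k\ge0$ and $\Lambda$ of type $Z$.
\end{prop}

\begin{proof}
We pass from $T'$ to $B'$ and then to $Z$.

{\em Step 1.} Let $\sT$ be a connected component of $\bun_{T'}$. Choose $E$ in
$\sT$, and form the torus $\cT=E\times^{T'}T$ over $C$. Twisting $E$ identifies
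$\bun_\cT$ with a fibre of $\bun_{T'}\to\bun_{\pi_0(Z)}$. The target is a disjoint
union of classifying stacks of finite groups. Hence the neutral component
$\bun^0_\cT$ is a finite \'etale cover of $\sT$. It is a gerbe, banded by
$H^0(C,\cT)$, over a connected algebraic group $A$ with tangent space
$H^1(C,{\rm Lie}\,\cT)$.

Let $Y\to C$ be an \'etale Galois cover, with group $F$, that splits $\cT$. Let
$P$ be the neutral component of $(J(Y)\otimes X_*(T))^F$. This is the Prym variety
of a local system of type $Z$. Taking the norm of a Poincar\'e bundle gives a map
$P\to\bun_\cT^0$. The induced homomorphism $P\to A$ is an isomorphism on tangent
spaces, so it is an isogeny. If $T_0$ is the neutral component of $H^0(C,\cT)$,
then $P\times BT_0\to\bun^0_\cT$ is finite and surjective. So is
$$C^k\times P\times BT_0\to\Sym^kC\times\sT .$$
By lemma \ref{lemma:span}, $\Sym^kC\times\sT$ is spanned.

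{\em Step 2.} Let $\sB\subset\bun_{B'}$ be the preimage of $\sT$. The quotients
of the lower central series of $U$ are representations of $T'$. Let $E_i$ be the
vector bundles that they associate to $E\in\sT$. Since $\sT$ has finite type,
there is an effective divisor $D$ with $H^0(C,E_i(-D))=0$ for all $i$ and $E$.

Let $\sB_D$ classify bundles in $\sB$ together with a reduction to $T'$ over $D$.
Lifting one step of the series at a time shows that $\sB_D\to\sT$ is a tower of
torsors under the vector bundles with fibres $H^1(C,E_i(-D))$. Likewise
$\sB_D\to\sB$ is a tower of torsors under the vector bundles with fibres
$H^0(D,E_i|_D)$. Hence $\Sym^kC\times\sB$ is spanned.

{\em Step 3.} Choose a $Z$-equivariant embedding $Z/B'\subset\PP(V)$. Let
$\lambda$ be the character by which $B'$ acts on the line of the base point. Let
$\sU\subset\bun_Z$ be open and of finite type. Let $\sQ_m$ classify bundles $E$ in
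$\sU$ together with an invertible subsheaf $L\subset E\times^ZV$ of degree $-m$
that lies in the cone over $E/B'$. This is closed in a relative Quot scheme, so it
is projective over $\sU$.

Every $Z$-bundle has a reduction to $B'$. Indeed, connected reductive groups over
$\C(C)$ are quasi-split, and $E/B'\to C$ is proper. So the images of the $\sQ_m$
cover $\sU(\C)$. They are closed, and they increase with $m$. Since $\C$ is
uncountable, some $\sQ_m\to\sU$ is onto.

Stratify $\sQ_m$ by the length $k$ of the zero scheme $D$ of $L\to E\times^ZV$.
Over a reduced piece $D$ is flat, and the subbundle $L(D)$ defines a reduction to
$B'$. Conversely, a reduction $E'$ and a divisor $D$ determine the subsheaf
$E'_\lambda(-D)$, where $E'_\lambda$ is the line bundle associated to $\lambda$.
Thus the piece is isomorphic to an open substack of $\Sym^kC\times\bun_{B'}$. By
step 2, $\sQ_m$ is spanned, and therefore so is $\sU$.
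\end{proof}

Let $\cL(G)$ be the set of local systems of type $Z_G(H)$, as $H$ runs over the
reductive subgroups of $G$. They have rank at most $\rk G$.

A connected component of the stack of semistable $G$-bundles is a smooth quotient
stack. It has a projective good quotient $M$, and its general point is stable
\cite{Ra}. Let $\widetilde M\to M$ be the desingularization given by theorem
\ref{thm:res}.

\begin{thm}\label{thm:motive}
For every curve $C$ of genus at least $2$ and every connected reductive group $G$,
the Chow motive of $\widetilde M$ is a direct summand of a finite sum
$$\bigoplus_j h(C^{k_j}\times P(\Lambda_j))(m_j),\qquad \Lambda_j\in\cL(G).$$
\end{thm}

\begin{proof}
Take for $\cP$ the products $C^k\times P(\Lambda)$ with $\Lambda\in\cL(G)$. By
\eqref{eq:bunfixed} and proposition \ref{prop:bun}, $\bun_G$ is admissible. So is
its semistable locus, being open. Apply theorem \ref{thm:general} and
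proposition \ref{prop:BS}.
\end{proof}

\begin{cor}
The variety $\widetilde M$ satisfies the standard conjectures, its Chow motive is
finite dimensional, and the Hodge classes on its powers are motivated.
\end{cor}

\begin{proof}
The motive is a summand of a sum of twisted motives of abelian varieties. The
three assertions follow from \cite[4.2]{Ar}, \cite{Kim} and \cite[0.6.2]{An}
respectively.
\end{proof}

A motive was followed through Kirwan's blow ups in \cite{FFZ}, for O'Grady's
moduli spaces, where the centres are known explicitly. Formula
\eqref{eq:bunfixed} is what allows us to do without such knowledge.

\section{Cycles on Prym Varieties}

In this section motives are homological, with complex coefficients. Let $Y\to C$
be an \'etale Galois cover with group $F$. For a complex representation $\rho$ of
$F$, put
$$W(\rho)=(h^1(Y)\otimes\rho)^F .$$
Its realization is $H^1(C,\rho)$, and its dual is $W(\rho^\vee)(1)$. The dimension
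of the realization is the even number
$$2m(\rho)=(2g-2)\dim\rho+2\dim\rho^F .$$
Let $\det W(\rho)$ be the summand of $W(\rho)^{\otimes 2m(\rho)}$ whose realization
is the top exterior power.

\subsection{Determinants}

The lemma below is Schoen's \cite{Sc}. We include the proof by geometric class
field theory given in \cite{PZ}. The case of the quaternion group was studied in
\cite{vGV}. We reach all finite groups by Brauer induction, the device used for
the constants in the functional equations of Artin $L$-functions \cite{D2}.

\begin{lemma}[Schoen]\label{lemma:schoen}
If $\chi$ has dimension one, then $\det W(\chi)\cong\C(-m(\chi))$.
\end{lemma}

\begin{proof}
It is enough to show that $\det H^1(C,\chi)$ contains a nonzero algebraic class
for each $\chi$. This gives a morphism $\C(-m(\chi))\to\det W(\chi)$, and the
transpose of the morphism for $\chi^{-1}$ is a multiple of its inverse. If $\chi$
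is trivial, we use the $g$th power of the polarization.

Otherwise let $n=2g-2$. The local system $\chi^{\boxtimes n}$ descends to a local
system $\chi^{(n)}$ on $\Sym^nC$, and
$$H^n(\Sym^nC,\chi^{(n)})=\det H^1(C,\chi).$$
Moreover $\chi^{(n)}=a^*L$, where $a:\Sym^nC\to\Pic^nC$ is the Abel--Jacobi map
and $L$ is a nontrivial local system of rank one. The fibres of $a$ are copies of
$\PP^{g-2}$, except for the canonical system $|K_C|\cong\PP^{g-1}$. So the sheaves
$R^ia_*\C$ are constant for $i<n$, and $R^na_*\C$ is supported at $K_C$. Since $L$
has no cohomology, restriction to $|K_C|$ is an isomorphism on
$H^n(-,\chi^{(n)})$.

By Poincar\'e duality, the cycle $|K_C|$, with a trivialization of the dual local
system along it, has a nonzero class in $\det H^1(C,\chi^{-1})$. Its pullback to
$Y^n$ is a complex linear combination of subvarieties. Exchanging $\chi$ and
$\chi^{-1}$ finishes the proof.
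\end{proof}

\begin{thm}\label{thm:det}
For every curve $C$ of genus at least $2$, every \'etale Galois cover, and every
representation $\rho$ of its group, $\det W(\rho)\cong\C(-m(\rho))$. In particular,
$\det H^1(C,\rho)$ is spanned by an algebraic class.
\end{thm}

\begin{proof}
Put $\delta(\rho)=\det W(\rho)(m(\rho))$. Then
$\delta(\rho\oplus\rho')\cong\delta(\rho)\otimes\delta(\rho')$. Let $\chi$ be a one
dimensional representation of a subgroup $F'\subset F$. Frobenius reciprocity gives
$$W(\Ind_{F'}^F\chi)\cong(h^1(Y)\otimes\chi)^{F'}.$$
Lemma \ref{lemma:schoen}, applied to $Y\to Y/F'$, shows that
$\delta(\Ind_{F'}^F\chi)$ is the unit motive. By Brauer's theorem there are sums
$\sigma$ and $\tau$ of such induced representations with
$\rho\oplus\sigma\cong\tau$. Hence
$$\delta(\rho)\cong\delta(\rho)\otimes\delta(\sigma)\cong\delta(\tau)\cong\C.\qedhere$$
\end{proof}

\begin{cor}
If a number field $E$ acts on $\Lambda$, then the Weil classes
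$\bigwedge_E^{\rm top}H^1(P(\Lambda),\Q)$ are algebraic.
\end{cor}

\begin{proof}
Their complex span is the sum of the lines
$\det H^1(C,\Lambda\otimes_{E,\iota}\C)$ over the embeddings $\iota:E\to\C$. A
rational class in the complex span of algebraic classes is algebraic.
\end{proof}

\subsection{Monodromy}

Let $C$ vary, together with a base point. The mapping classes that fix the
homomorphism $\pi_1(C)\to F$ form a subgroup of finite index, and it acts on each
$H^1(C,\rho)$. The neutral component of the Zariski closure of its image is the
{\em connected monodromy group}.

For an irreducible $\rho$, let $S(\rho)$ be the symplectic, special orthogonal or
special linear group of $H^1(C,\rho)$, according as $\rho$ is orthogonal,
symplectic or not self dual. Landesman, Litt and Sawin \cite[theorem 1.9]{LLS}
prove that the connected monodromy group of $H^1(C,\rho)$ is $S(\rho)$ when
$g\ge2\dim\rho+2$. Their result for several representations at once is stated
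under a bound on {\em all} irreducible representations of $F$. We need it under a
bound on the given ones only. The proof below is a variant of their method of
recovering $\rho$ from Schiffer variations.

\begin{prop}\label{prop:mon}
Let $\rho_1,\dots,\rho_s$ be irreducible representations of dimension at most $r$,
no two of which are isomorphic or dual. If $g\ge2r+2$, then the connected monodromy
group of $\bigoplus H^1(C,\rho_j)$ is $\prod S(\rho_j)$.
\end{prop}

\begin{proof}
The group maps onto each factor. The factors are $Sp_n$ or $SL_n$ with $n\ge6$, or
$SO_n$ with $n\ge20$, so their Lie algebras are simple. By the lemma of Goursat and
Ribet \cite{Ri}, it suffices to treat two factors. If the group is not their
product, then its Lie algebra is the graph of an isomorphism. In these dimensions
an isomorphism carries the standard representation to itself or to its dual.

After dualizing $\rho_2$ if necessary, we get an isomorphism
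$\phi:H^1(C,\rho_1)\to H^1(C,\rho_2)$ that commutes with the connected monodromy
group. It is unique up to a scalar, so it has a pure Hodge type by the theorem of
the fixed part. Both sides have types $(1,0)$ and $(0,1)$, so $\phi$ has type
$(0,0)$ throughout the family. We will deduce that $\rho_1\cong\rho_2$, which is a
contradiction.

Let $E$ be the flat bundle of one of the $\rho_j$ or their duals, and let $e$ be
its rank. It is semistable of degree $0$. For any $x\in C$, the sections of
$E\otimes K_C(-x)$ generate it at the generic point. If not, they would generate a
subsheaf of rank at most $e-1$, with Harder--Narasimhan slopes in $[0,2g-3]$.
Riemann--Roch and Clifford's theorem \cite[2.1]{BGN} would give
$$e(g-2)\le(e-1)(g-\tfrac12).$$
This says $2g\le3e+1$, which is excluded.

Let $E_j$ be the flat bundle of $\rho_j$. The codifferential of the period map is
the multiplication
$$H^0(E_j\otimes K_C)\otimes H^0(E_j^\vee\otimes K_C)\to H^0(K_C^2),$$
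and $\phi$ identifies these maps for $j=1,2$. Evaluate at a general point $y$. By
generic generation, the left kernel of the resulting pairing consists of the
sections that vanish at $y$, and the quotient by it is the fibre of
$E_j\otimes K_C$. Hence there is a meromorphic isomorphism $\psi:E_1\to E_2$ such
that $\phi(s)=\psi s$ for all holomorphic forms $s$. This construction works in
families, so $\psi$ is meromorphic on the universal curve over a small ball in
Teichm\"uller space.

Choose a general $x\in C$, with local coordinate $z$. Let $C_t$ be the Schiffer
variation at $x$, obtained by regluing a small disc along $z\mapsto z+t/z$. The
complement of the disc does not change. On it we can differentiate a family of
holomorphic forms $s_t$ with values in $\rho_1$. The derivative $\dot s$ at $t=0$
represents the Gauss--Manin derivative. If $s_0=f(z)dz$, then $\dot s$ extends to
$C$ with the polar part of $\pm d(f(z)/z)$.

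Suppose that $s_0(x)=0$. Then $\dot s$ is holomorphic, and so is the derivative of
$\psi_ts_t$. Since $\phi$ is flat, the latter equals $\phi(\dot s)=\psi_0\dot s$.
Thus $\dot\psi s_0=0$. Such forms $s_0$ generate generically, so $\dot\psi=0$.

In other words, the covariant derivative of $\psi$ at a general point $y$ vanishes
on a certain tangent vector $v_x$ to the universal curve. The cotangent space at
$y$ is $H^0(K_C^2(y))$, and $v_x$ is evaluation at $x$ up to a nonzero factor. These
vectors span the tangent space as $x$ varies. So $\psi$ is flat, and
$\rho_1\cong\rho_2$.
\end{proof}

\section{The Hodge Conjecture}

\subsection{Galois covers}

The Hodge conjecture for the general Prym variety of a double cover is due to
Biswas and Paranjape \cite{BP}. The recent preprint \cite{O2} treats all powers of
general abelian covers.

\begin{thm}\label{thm:covers}
Let $C$ be a very general curve of genus $g\ge2r+2$, where $r\ge1$. Let
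$\Lambda_1,\dots,\Lambda_n$ be local systems with finite monodromy, whose complex
irreducible constituents have rank at most $r$. Then the Hodge conjecture holds for
every product of copies of $C$ and the $P(\Lambda_i)$.

In particular it holds for all powers of an \'etale Galois cover of $C$, and of its
Jacobian, if the irreducible representations of the Galois group have dimension at
most $r$.
\end{thm}

\begin{proof}
Choose a Galois cover $Y$ that trivializes all the $\Lambda_i$. Let
$\rho_1,\dots,\rho_s$ be their constituents together with the trivial
representation, listed up to isomorphism and duality. With complex coefficients,
the homological motive of the product is a summand of a sum of twisted tensor
products of the $W(\rho_j)$ and $W(\rho_j^\vee)$.

For very general $C$, the Hodge group of $H^1(Y)$ contains the connected monodromy
group \cite[7.5]{D1}. By proposition \ref{prop:mon}, Hodge classes are therefore
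invariant under $\prod S(\rho_j)$. By the first fundamental theorem of invariant
theory, the invariant tensors are spanned by permuted products of tensors of two
kinds. The first are the canonical elements of
$H^1(C,\rho_j)\otimes H^1(C,\rho_j^\vee)$. These are components of the diagonal of
$Y$, so they are algebraic. The second are the determinants, which are algebraic
by theorem \ref{thm:det}.

For the last assertion, take $\Lambda$ to be the regular representation.
\end{proof}

\begin{cor}
Let $E$ be a CM field that is abelian over $\Q$, for instance an imaginary
quadratic field. There are abelian varieties of Weil type for $E$, of arbitrarily
large dimension and with Hodge group the full special unitary group, all of whose
powers satisfy the Hodge conjecture.
\end{cor}

\begin{proof}
Write $E=\Q(\zeta_m)^H$, and let $F=\mu_m\rtimes H$ act on $\Lambda=\Q(\zeta_m)$.
The constituents $\Lambda\otimes_{E,\iota}\C$ are irreducible of dimension $|H|$.
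They are distinct, and none is self dual. For $g\ge2|H|+2$, the group $F$ is a
quotient of $\pi_1(C)$. Take $P(\Lambda)$ for a very general $C$. Its Hodge group
contains the special unitary group by proposition \ref{prop:mon}, and it is no
larger by theorem \ref{thm:det}.
\end{proof}

Branched covers can be handled too, using two recent preprints. Nothing else in
this paper depends on them. The first \cite{O1} proves the Hodge conjecture for
abelian varieties $B$ of CM type. The second \cite{O2} proves it for $J\times B$,
where $J$ is the Jacobian at a Hodge generic point of the full marked family of
abelian covers of any given topological type.

\begin{thm}
Let $F$ be a finite group whose irreducible representations have dimension at most
$r$. Let $Y$ be a very general curve with an action of $F$ of a given topological
type, and suppose that $Y/F$ has genus greater than $\max(2r+1,r^2)$. Granting
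\cite{O1, O2}, the Hodge conjecture holds for all powers of $Y$.
\end{thm}

\begin{proof}
Define $W(\rho)$ and its determinant as before. Call a motive CM if it is a summand
of a twist of the motive of a CM abelian variety.

Consider first a cyclic cover and a character $\chi$. The conjugates of
$\det W(\chi)$ form a rational Hodge structure of rank one over a cyclotomic field.
It has a commutative Mumford--Tate group, so it is a summand of a twist of $H^*(B)$
for some $B$ of CM type. It is also constant along the marked family. The inclusion
and the projection are algebraic at Hodge generic points by \cite{O2}, and hence at
all points by specialization. Thus $\det W(\chi)$ is CM for every cyclic cover.
Motives with one dimensional realization are invertible. So the proof of theorem
\ref{thm:det} shows that every $\det W(\rho)$ is CM.

By \cite[theorem 1.3]{LLS}, the connected monodromy group of $H^1(Y)$ is the
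commutator subgroup of the centralizer of $F$ in the symplectic group, which is
$\prod S(\rho_j)$. As above, a Hodge class on $Y^n$ then lies in the image of an
algebraic correspondence from a sum of CM motives. Hodge groups are reductive, so
the class lifts to a complex combination of Hodge classes on CM abelian varieties.
These are algebraic by \cite{O1}.
\end{proof}

\subsection{The moduli space}

\begin{thm}\label{thm:main}
Let $G$ be a connected reductive group and $C$ a very general curve of genus $g$.
Let $M$ be any component of the moduli space of semistable $G$-bundles on $C$. The
Hodge conjecture holds for $\widetilde M$ and all its powers in each of the
following cases:
\begin{enumerate}
\item $G$ is arbitrary and $g\ge2\rk G+2$;
\item $G$ is $PGL_n$, $Sp_{2n}$, $SO_n$ or $Spin_n$, and $g\ge4$;
\item $G$ is $GL_n$ or $SL_n$, and $g\ge2$.
\end{enumerate}
\end{thm}

\begin{proof}
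By theorem \ref{thm:motive}, it suffices to know the Hodge conjecture for products
of copies of $C$ and of the $P(\Lambda)$ with $\Lambda\in\cL(G)$. These local
systems have rank at most $\rk G$, so (1) follows from theorem \ref{thm:covers}.

For (2) we check that their monodromy is abelian, so that we can take $r=1$. The
centralizer of a reductive subgroup of $O_n$ or $Sp_{2n}$ is a product of general
linear, orthogonal and symplectic groups. Its group of components is abelian. For
$SO_n$ and $Spin_n$, the action on $X^*(T)\otimes\Q$ factors through the group of
components of the corresponding centralizer in $O_n$. For $H\subset PGL_n$,
commutators of lifts to $GL_n$ define a homomorphism
$Z_{PGL_n}(H)\to\Hom(H,\Gm)$. Its kernel is the image of a centralizer in $GL_n$,
so it is connected.

In case (3) the local systems are constant, because centralizers in $GL_n$ are
connected. Only $C$ and its Jacobian occur. The connected monodromy group is
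$Sp_{2g}$ in every genus, and the proof of theorem \ref{thm:covers} applies.
\end{proof}

It remains to see that the Prym varieties and their Weil classes really occur. In
particular, the analogue for $\widetilde M$ of the results of \cite{AD} is false.

\begin{prop}\label{prop:example}
Let $M$ be the moduli space of $PGL_3$-bundles of degree $1$ on a very general curve
of genus $g\ge4$. Then $H^4(\widetilde M,\Q)$ is not in the Tannakian category of
Hodge structures generated by $H^1(C,\Q)$. If $g\equiv1\pmod 3$, then
$H^{2g}(\widetilde M,\Q)$ contains a twist of the space of Weil classes of the Prym
variety of a cyclic triple cover.
\end{prop}

\begin{proof}
We have $M=N/J(C)[3]$, where $N$ is the smooth moduli space of bundles of rank $3$
with a fixed determinant of degree $1$. A nonzero $\eta\in J(C)[3]$ defines a cyclic
triple cover, with character $\chi$ and Prym variety $P$. The fixed locus $N^\eta$
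is a torsor under $P$, and $J(C)[3]$ acts on its cohomology through the Galois group
$\Z/3$ \cite{NR}. The varieties $V=N^\eta/J(C)[3]$ are the irreducible components of
the singular locus of $M$.

The map $f:\widetilde M\to M$ is an isomorphism over the smooth locus, and its
fibres over $V$ have positive dimension. An ample class therefore gives a constant
summand of $R^2f_*\Q$ over a dense open subset of $V$. Since $M$ is a rational
homology manifold, the decomposition theorem yields embeddings
$$H^i(P,\Q)^{\Z/3}(-1)=H^i(V,\Q)(-1)\subset H^{i+2}(\widetilde M,\Q).$$

For $i=2$, the complexified left side contains $H^1(C,\chi)\otimes H^1(C,\chi^{-1})$.
By proposition \ref{prop:mon}, the Hodge group contains a factor $S(\chi)$ that acts
nontrivially on this space and trivially on $H^1(C)$. This proves the first
assertion. If $3$ divides $g-1$, then $\det H^1(C,\chi^{\pm1})$ is fixed by $\Z/3$,
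and the case $i=2g-2$ gives the second.
\end{proof}

The lower bounds on the genus in theorems \ref{thm:covers} and \ref{thm:main} enter
only through proposition \ref{prop:mon}. The cycles themselves exist for every
curve. Both theorems therefore hold in any genus in which the connected monodromy
group is $\prod S(\rho_j)$.

\begin{thebibliography}{BKN}

\bibitem[An]{An} Y. Andr\'e, {\em Pour une th\'eorie inconditionnelle des motifs},
Publ. Math. IH\'ES 83 (1996).

\bibitem[Ar]{Ar} D. Arapura, {\em Motivation for Hodge cycles}, Adv. Math. 207 (2006).

\bibitem[AD]{AD} D. Arapura, A. Dhillon, {\em The motive of the moduli stack of
$G$-bundles over the universal curve}, arXiv:math/0609505.

\bibitem[BKN]{BKN} V. Balaji, A. King, P. Newstead, {\em Algebraic cohomology of the
moduli space of rank 2 vector bundles on a curve}, Topology 36 (1997).

\bibitem[dB]{dB} S. del Ba\~no, {\em On the Chow motive of some moduli spaces},
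J. Reine Angew. Math. 532 (2001).

\bibitem[Be]{Be} D. Bergh, {\em Functorial destackification of tame stacks with
abelian stabilisers}, Compos. Math. 153 (2017).

\bibitem[BR]{BR} D. Bergh, D. Rydh, {\em Functorial destackification and weak
factorization of orbifolds}, arXiv:1905.00872.

\bibitem[BN]{BN} I. Biswas, M. S. Narasimhan, {\em Hodge classes of moduli spaces of
parabolic bundles over the general curve}, J. Algebraic Geom. 6 (1997).

\bibitem[BP]{BP} I. Biswas, K. Paranjape, {\em The Hodge conjecture for general Prym
varieties}, J. Algebraic Geom. 11 (2002).

\bibitem[BS]{BS} S. Bloch, V. Srinivas, {\em Remarks on correspondences and algebraic
cycles}, Amer. J. Math. 105 (1983).

\bibitem[BGN]{BGN} L. Brambila-Paz, I. Grzegorczyk, P. Newstead, {\em Geography of
Brill--Noether loci for small slopes}, J. Algebraic Geom. 6 (1997).

\bibitem[BG]{BG} A. Braverman, D. Gaitsgory, {\em Geometric Eisenstein series},
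Invent. Math. 150 (2002).

\bibitem[Br1]{Br1} M. Brion, {\em Equivariant Chow groups for torus actions},
Transform. Groups 2 (1997).

\bibitem[Br2]{Br2} M. Brion, {\em Homomorphisms of algebraic groups: representability
and rigidity}, Michigan Math. J. 72 (2022).

\bibitem[CL]{CL} S. Canning, H. Larson, {\em On the Chow and cohomology rings of
moduli spaces of stable curves}, arXiv:2208.02357.

\bibitem[D1]{D1} P. Deligne, {\em La conjecture de Weil pour les surfaces K3},
Invent. Math. 15 (1972).

\bibitem[D2]{D2} P. Deligne, {\em Les constantes des \'equations fonctionnelles des
fonctions $L$}, Lecture Notes in Math. 349 (1973).

\bibitem[EG]{EG} D. Edidin, W. Graham, {\em Equivariant intersection theory},
Invent. Math. 131 (1998).

\bibitem[ER]{ER} D. Edidin, D. Rydh, {\em Canonical reduction of stabilizers for Artin
stacks with good moduli spaces}, Duke Math. J. 170 (2021).

\bibitem[FFZ]{FFZ} S. Floccari, L. Fu, Z. Zhang, {\em On the motive of O'Grady's
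ten-dimensional hyper-K\"ahler varieties}, arXiv:1911.06572.

\bibitem[vGV]{vGV} B. van Geemen, A. Verra, {\em Quaternionic Pryms and Hodge classes},
Topology 42 (2003).

\bibitem[Kim]{Kim} S. Kimura, {\em Chow groups are finite dimensional, in some sense},
Math. Ann. 331 (2005).

\bibitem[Kir]{Kir} F. Kirwan, {\em Partial desingularisations of quotients of
nonsingular varieties and their Betti numbers}, Ann. of Math. 122 (1985).

\bibitem[LLS]{LLS} A. Landesman, D. Litt, W. Sawin, {\em Big monodromy for higher Prym
representations}, Geom. Topol. 29 (2025); numbering as in arXiv:2401.13906.

\bibitem[Lu]{Lu} D. Luna, {\em Slices \'etales}, M\'em. Soc. Math. France 33 (1973).

\bibitem[NR]{NR} M. S. Narasimhan, S. Ramanan, {\em Generalised Prym varieties as fixed
points}, J. Indian Math. Soc. 39 (1975).

\bibitem[O1]{O1} OpenAI, {\em The rational Hodge conjecture for CM abelian varieties},
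preprint (2026), github.com/openai/math.

\bibitem[O2]{O2} OpenAI, {\em Abelian covers, Gale correspondences, and the Hodge
conjecture for powers}, preprint (2026), github.com/openai/math.

\bibitem[PZ]{PZ} D. Patel, Y. Zhang, {\em Algebraicity of Hodge classes on some
generalized Prym varieties}, arXiv:2506.13729.

\bibitem[Ra]{Ra} A. Ramanathan, {\em Moduli for principal bundles over algebraic curves
I, II}, Proc. Indian Acad. Sci. Math. Sci. 106 (1996).

\bibitem[Ri]{Ri} K. Ribet, {\em Galois action on division points of abelian varieties
with real multiplications}, Amer. J. Math. 98 (1976).

\bibitem[Sc]{Sc} C. Schoen, {\em Hodge classes on self-products of a variety with an
automorphism}, Compositio Math. 65 (1988).

\bibitem[Vi]{Vi} C. Vial, {\em Remarks on motives of abelian type}, Tohoku Math. J. 69
(2017).

\end{thebibliography}

\end{document}
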